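\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{atheorem}{Theorem}
\renewcommand{\theatheorem}{\Alph{atheorem}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem*{stmod}{Steinberg module}
\newtheorem*{outline}{Outline}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\St}{St}
\DeclareMathOperator{\cd}{cd}
\DeclareMathOperator{\vcd}{vcd}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Coind}{Coind}
\DeclareMathOperator{\HH}{H}
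\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\F}{\mathbb F}
\newcommand{\M}{\mathcal M}
\newcommand{\bv}{\mathbf v}

\title{The cohomological dimension of thin subgroups of $\SL_n(\Z)$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $n\geq 4$. We prove that a Zariski dense subgroup of $\SL_n(\Z)$ has finite index if and only if its virtual cohomological dimension is $\binom n2$. We also prove a gap theorem: every Zariski dense subgroup of infinite index has virtual cohomological dimension at most $\binom n2-\lfloor (n+1)/5\rfloor$. No finiteness property of the subgroup is assumed.
\end{abstract}
\tableofcontents

\section{Introduction}

A subgroup of $\SL_n(\Z)$ is \emph{thin} if it is Zariski dense in $\SL_n$ and has infinite index. Thin groups arise in geometry and in Diophantine problems, and there are few general ways to tell them apart from subgroups of finite index \cite{Sarnak,KLLR}.

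One such way is the virtual cohomological dimension. By work of Borel--Serre \cite{BS}, it equals $\binom n2$ for subgroups of finite index, so a subgroup of smaller dimension has infinite index. In a cocompact lattice the converse holds as well, by Strebel's theorem on Poincar\'e duality groups \cite{Strebel}. In $\SL_n(\Z)$ the converse fails for two evident reasons. The upper unitriangular group has dimension $\binom n2$, and for $n=2$ so does every infinite subgroup. This leaves the following question.
\begin{quote}
Can a thin subgroup of $\SL_n(\Z)$, with $n\geq3$, have virtual cohomological dimension $\binom n2$?
\end{quote}
For $n=3$, a negative answer would settle the closed case of a question of Long--Reid \cite{LR}, who asked whether $\SL_3(\Z)$ contains the fundamental group of a finite-volume hyperbolic $3$-manifold.

Dimension bounds are known for discrete groups in terms of their critical exponents \cite{Kapovich,CMW}, and for Anosov groups \cite{CT}. To our knowledge, there was no $n\geq3$ for which a bound below $\binom n2$ was known for all thin subgroups.

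We answer the question for every $n\geq4$. Call $\Lambda\leq\SL_n(\Z)$ \emph{strongly irreducible} if no finite-index subgroup of $\Lambda$ preserves a proper nonzero subspace of $\Q^n$. Zariski dense subgroups have this property.

\begin{atheorem}\label{thA}
Let $n\geq4$ and let $\Lambda\leq\SL_n(\Z)$ be strongly irreducible. Then $\Lambda$ has finite index if and only if $\vcd\Lambda=\binom n2$.
\end{atheorem}

Our second theorem shows that the number of excluded dimensions grows at least linearly with $n$.

\begin{atheorem}\label{thB}
Let $n\geq4$ and let $\Lambda\leq\SL_n(\Z)$ be a strongly irreducible subgroup of infinite index, for instance a thin subgroup. Then
\[\vcd\Lambda\leq\binom n2-\left\lfloor\frac{n+1}5\right\rfloor.\]
\end{atheorem}

We do not expect this bound to be sharp. We also do not settle the case $n=3$; see Remark~\ref{rem:three}.

\begin{stmod}
For a nonzero finite-dimensional $\Q$-vector space $V$, the \emph{Steinberg module} $\St(V)$ is the reduced integral homology, in degree $\dim V-2$, of the poset of proper nonzero subspaces of $V$. Let $\Gamma\leq\SL_n(\Z)$ be the principal congruence subgroup of level $3$. If $\Lambda\leq\Gamma$ is any subgroup and $M$ is any $\Z\Lambda$-module, then Shapiro's lemma and Borel--Serre duality give
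\begin{equation}\label{eq:duality}
\HH^{\binom n2-k}(\Lambda;M)\cong\HH_k\left(\Gamma;\St(\Q^n)\otimes\Coind_\Lambda^\Gamma M\right).
\end{equation}
\end{stmod}

We show that, for small $k$, the right side can be nonzero only if $\Lambda$ contains a certain pair of unipotent elements. For a nonzero vector $v$ and a nonzero linear form $f$ with $f(v)=0$, let $t(v,f)$ be the transvection $x\mapsto x+f(x)v$. A \emph{pencil} is a pair of one of the two forms
\[\{t(v,f),\,t(v,f')\}\quad\text{with $f,f'$ independent},\qquad
\{t(v,f),\,t(v',f)\}\quad\text{with $v,v'$ independent}.\]
A strongly irreducible subgroup containing a pencil has finite index (Proposition~\ref{prop:pencil}). Theorems \ref{thA} and \ref{thB} therefore reduce to the next two statements, which need no irreducibility hypothesis.

\begin{atheorem}\label{thC}
Let $n\geq4$ and suppose that $\Lambda\leq\Gamma$ contains no pencil. Then for every $\Z\Lambda$-module $M$,
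\[\left(\St(\Q^n)\otimes\Coind_\Lambda^\Gamma M\right)_\Gamma=0.\]
\end{atheorem}

\begin{atheorem}\label{thD}
Under the same hypotheses,
\[\HH_k\left(\Gamma;\St(\Q^n)\otimes\Coind_\Lambda^\Gamma M\right)=0\quad\text{for }k<\left\lfloor\frac{n+1}5\right\rfloor.\]
\end{atheorem}

\begin{outline}
The plan of the proof of Theorem~\ref{thC} comes from Abdelnaim's vanishing theorem for the top cohomology of $\Gamma_{0,n}^+(p)$ \cite{Abd}, which Abdelnaim--Miller \cite{AM} extended to codimensions one and two. There, the Steinberg coinvariants are generated by frames labelled by a point of $\mathbb P^{n-1}(\F_p)$, and they are killed in two steps. A generator vanishes if some pair of its frame vectors satisfies a condition in rank two. Each remaining generator is then placed in a three-term Bykovski\u\i\ relation \cite{Byk} whose other two terms have already vanished.

We carry out the same two steps with the possibly infinite set $\Lambda\backslash\Gamma$ in place of $\mathbb P^{n-1}(\F_p)$. The orientation-reversing symmetries used in \cite{Abd} for the first step are replaced by duality for subgroups of $\SL_2(\Z)$. The additive combinatorics used for the second step is replaced by a commutator calculation.

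Section~\ref{sec:prelim} collects the facts we need about Steinberg modules and coinduction. Section~\ref{sec:pencils} proves the finite-index criterion. Section~\ref{sec:rich} contains the two steps above and the proofs of Theorems \ref{thC} and \ref{thA}. In Section~\ref{sec:four} we apply the case $n=4$ to subgroups of direct products. In Section~\ref{sec:koszul} we combine this with the Koszul property of Steinberg modules, due to Miller--Nagpal--Patzt \cite{MNP}, to prove Theorems \ref{thD} and \ref{thB}.
\end{outline}

\section{Steinberg modules and coinduction}\label{sec:prelim}

Throughout, $V=\Q^n$ and $\Gamma$ is the kernel of $\GL_n(\Z)\to\GL_n(\Z/3)$. It is torsion-free and contained in $\SL_n(\Z)$. Tensor products of modules are taken over $\Z$.

\subsection{Cohomological dimension}

We write $\cd$ for cohomological dimension over $\Z$, so that $\vcd\Lambda=\cd(\Lambda\cap\Gamma)$ for $\Lambda\leq\SL_n(\Z)$. We use the following standard facts \cite[Chapter VIII]{Brown}. The invariant $\cd$ is monotone under inclusion and subadditive in extensions. It is unchanged on passing to a finite-index subgroup of a torsion-free group. For a finitely generated torsion-free nilpotent group it is the Hirsch length.

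For a subspace $W\subseteq V$, let $\Gamma(W)$ and $\Gamma(V/W)$ be the groups of automorphisms of the lattices $W\cap\Z^n$ and $\Z^n/(W\cap\Z^n)$ that are trivial modulo $3$. An element of $\Gamma$ preserving $W$ induces an element of each of these groups. In particular,
\begin{equation}\label{eq:line}
\text{an element of $\Gamma$ that preserves a line in $V$ fixes it pointwise.}
\end{equation}

\begin{theorem}[{Borel--Serre \cite[\S11.4]{BS}}]\label{thm:BS}
Let $A_1,\dots,A_h$ be nonzero finite-dimensional $\Q$-vector spaces and let $H$ be a torsion-free arithmetic subgroup of $\prod_i\SL(A_i)$. Put $\nu=\sum_i\binom{\dim A_i}2$. Then $\cd H=\nu$, and for every $\Z H$-module $N$ and every $q$,
\[\HH^{\nu-q}(H;N)\cong\HH_q\left(H;\St(A_1)\otimes\dots\otimes\St(A_h)\otimes N\right).\]
\end{theorem}

\subsection{Apartment classes}

The following facts can be found in \cite{Solomon,LS,MNP}. The group $\St(V)$ is free abelian, and it is $\Z$ if $\dim V=1$. Every basis $\bv=(v_1,\dots,v_n)$ of $V$ defines an \emph{apartment class} $[\bv]\in\St(V)$, and these classes generate $\St(V)$. We have $g[\bv]=[g\bv]$ for $g\in\GL(V)$, and permuting the vectors multiplies $[\bv]$ by the sign of the permutation. Apartment classes satisfy the three-term relation
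\begin{equation}\label{eq:three}
[v_1,v_2,v_3,v_4,\dots,v_n]=[v_1,v_2,v_2+v_3,v_4,\dots,v_n]+[v_1,v_2+v_3,v_3,v_4,\dots,v_n].
\end{equation}
Finally, concatenation of bases defines an associative product
\begin{equation}\label{eq:product}
\St(V')\otimes\St(V'')\longrightarrow\St(V'\oplus V''),
\end{equation}
which is equivariant for $\GL(V')\times\GL(V'')$.

\subsection{Coinduced modules}

Let $\Lambda\leq\Gamma$ and let $M$ be a $\Z\Lambda$-module. Set
\[\M=\Coind_\Lambda^\Gamma M=\{F\colon\Gamma\to M\mid F(\lambda\gamma)=\lambda F(\gamma)\text{ for }\lambda\in\Lambda,\ \gamma\in\Gamma\},\]
with $\Gamma$ acting by right translation. Let $Y=\Lambda\backslash\Gamma$. The stabilizer of $y=\Lambda\gamma$ is $\Lambda_y=\gamma^{-1}\Lambda\gamma$. If $\Lambda$ contains no pencil, then neither does any $\Lambda_y$.

For $Z\subseteq Y$, let $\M_Z\subseteq\M$ consist of the functions that vanish on all cosets outside $Z$. A finite partition of $Z$ gives a direct sum decomposition of $\M_Z$.

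\begin{lemma}\label{lem:coind}
Let $H\leq\Gamma$ and let $Z\subseteq Y$ be $H$-invariant. If $\cd(H\cap\Lambda_y)<q$ for every $y\in Z$, then $\HH^q(H;\M_Z)=0$.
\end{lemma}
\begin{proof}
The $H$-module $\M_Z$ is the direct product of the modules $\M_{yH}$ over the $H$-orbits $yH\subseteq Z$, and $\M_{yH}$ is coinduced from $H\cap\Lambda_y$. Cohomology commutes with direct products, so the claim follows from Shapiro's lemma.
\end{proof}

\section{Pencils of transvections}\label{sec:pencils}

The criterion in this section is a variant of a theorem of Venkataramana \cite{Venky} on Zariski dense subgroups. We give a direct proof under the weaker hypothesis of strong irreducibility. Let $e_{ij}$ denote the elementary matrices.

\begin{theorem}[Tits \cite{Tits}]\label{thm:tits}
For $n\geq3$ and $N\geq1$, the matrices $e_{ij}^N$ with $i\neq j$ generate a finite-index subgroup of $\SL_n(\Z)$.
\end{theorem}

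\begin{lemma}\label{lem:family}
Suppose that any two members of a family of $d$-dimensional subspaces meet in dimension at least $d-1$. Then the intersection of the family has dimension at least $d-1$, or its sum has dimension at most $d+1$.
\end{lemma}
\begin{proof}
We may assume that there are distinct members $X,X'$. Put $D=X\cap X'$ and $P=X+X'$. A member not containing $D$ meets $X$ and $X'$ in two distinct hyperplanes of itself, so it lies in $P$. Suppose there were members $X_1\not\supseteq D$ and $X_2\not\subseteq P$. Then $X_1\subseteq P$ and $X_2\cap P=D$. Thus $X_1\cap X_2$ is a proper subspace of $D$, which has dimension $d-1$. This is a contradiction.
\end{proof}

\begin{proposition}\label{prop:pencil}
Let $n\geq3$. A strongly irreducible subgroup $\Lambda\leq\SL_n(\Z)$ that contains a pencil has finite index.
\end{proposition}
\begin{proof}
The inverse transpose preserves strong irreducibility and exchanges the two kinds of pencil. So we may assume that the pencil is $\{t(v,f),t(v,f')\}$. Since $t(v,f)^m=t(v,mf)$, every finite-index subgroup of $\Lambda$ contains such a pencil. We may therefore also assume that the Zariski closure of $\Lambda$ is connected. Every nonempty Zariski open subset of $\Lambda$ is then dense.

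For $0\neq w\in V$, let $w^\perp\subset V^*$ be the annihilator of $w$, and let $X_w\subseteq w^\perp$ be the span of the forms $g$ with $t(w,g)\in\Lambda$. We have $t(w,g)t(w,g')=t(w,g+g')$. Hence each nonzero element of $X_w$ has a nonzero integer multiple $g$ with $t(w,g)\in\Lambda$. Also $X_{\gamma w}=\gamma X_w$ for $\gamma\in\Lambda$. Put $d=\dim X_v$, so that $2\leq d\leq n-1$.

Suppose that $X_w\not\subseteq v^\perp$, and choose $t(w,g)\in\Lambda$ with $g(v)\neq0$. If $t(v,\ell)\in\Lambda$ and $\ell(w)=0$, then
\[t(w,g)\,t(v,\ell)\,t(w,g)^{-1}\,t(v,\ell)^{-1}=t(w,g(v)\ell).\]
It follows that $X_v\cap w^\perp\subseteq X_w$, and so $\dim(X_v\cap X_w)\geq d-1$.

The set of $\gamma\in\Lambda$ with $\gamma X_v\not\subseteq v^\perp$ is open. It is nonempty because $\Lambda v$ spans $V$. The closed condition
\[\dim(X_v\cap\gamma X_v)\geq d-1\]
holds on this dense set, hence on all of $\Lambda$. Lemma~\ref{lem:family} now applies to the family $\{\gamma X_v\}_{\gamma\in\Lambda}$. Since $V^*$ is irreducible, this family has intersection $0$ and sum $V^*$. As $d\geq2$, we get $d=n-1$. Thus $X_w=w^\perp$ for every $w\in\Lambda v$.

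Choose a basis $w_1,\dots,w_n$ of $V$ inside $\Lambda v$, with dual basis $w_1^*,\dots,w_n^*$. For some $N\geq1$, the group $\Lambda$ contains $t(w_i,Nw_j^*)$ for all $i\neq j$. By Theorem~\ref{thm:tits}, it contains a finite-index subgroup of $\SL(\bigoplus_i\Z w_i)$. The latter group is commensurable with $\SL_n(\Z)$.
\end{proof}

\section{Rich bases}\label{sec:rich}

\begin{definition}
Let $\bv=(v_1,\dots,v_n)$ be a basis of $V$. For $i\neq j$, let $G_{ij}(\bv)\cong\SL_2(\Q)$ be the subgroup of $\SL(V)$ that preserves $\langle v_i,v_j\rangle$ and fixes all other vectors of $\bv$. Given $\Lambda\leq\Gamma$, we say that $\bv$ is \emph{$\Lambda$-rich} if $\Lambda\cap G_{ij}(\bv)\neq1$ for all $i\neq j$.
\end{definition}

Richness does not depend on the order of the basis. We write $v_1^*,\dots,v_n^*$ for the dual basis.

\subsection{Generators that vanish in rank two}

\begin{lemma}\label{lem:kill}
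Let $n\geq2$ and $\Lambda\leq\Gamma$. Let $\bv$ be a basis of $V$ and let $Z\subseteq Y$. Suppose that $\bv$ is not $\Lambda_y$-rich for any $y\in Z$. Then $[\bv]\otimes F$ vanishes in $(\St(V)\otimes\M)_\Gamma$ for every $F\in\M_Z$.
\end{lemma}
\begin{proof}
The set $Z$ is covered by the finitely many sets
\[Z_{ij}=\{y\in Y\mid\Lambda_y\cap G_{ij}(\bv)=1\}.\]
After writing $F$ as a finite sum and reordering $\bv$, we may assume that $F\in\M_{Z_{12}}$.

Put $A=\langle v_1,v_2\rangle$ and $H=\Gamma\cap G_{12}(\bv)$. Then $H$ is a torsion-free arithmetic subgroup of $\SL(A)$. It preserves $Z_{12}$ and acts freely on it. Theorem~\ref{thm:BS} and Lemma~\ref{lem:coind} give
\[(\St(A)\otimes\M_{Z_{12}})_H\cong\HH^1(H;\M_{Z_{12}})=0.\]
Multiplication by $[v_3,\dots,v_n]$ is an $H$-equivariant map $\St(A)\to\St(V)$. It induces a map
\[(\St(A)\otimes\M_{Z_{12}})_H\longrightarrow(\St(V)\otimes\M)_\Gamma\]
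that sends $[v_1,v_2]\otimes F$ to $[\bv]\otimes F$.
\end{proof}

\subsection{Adjacent rich bases}

Suppose that $1\neq\alpha\in\Gamma\cap G_{ij}(\bv)$ preserves a line $\Q w\subset\langle v_i,v_j\rangle$. By \eqref{eq:line} it fixes $w$. Since it has determinant $1$,
\begin{equation}\label{eq:transv}
\alpha=t(w,g)\quad\text{for a nonzero form $g$ with $g(v_k)=0$ for all $k\neq i,j$.}
\end{equation}

\begin{lemma}\label{lem:moves}
Let $n\geq3$, suppose that $\Lambda\leq\Gamma$ contains no pencil, and let $\bv$ be $\Lambda$-rich. Then a nontrivial element $\alpha\in\Lambda\cap G_{ij}(\bv)$ preserves neither $\Q v_i$ nor $\Q v_j$.
\end{lemma}
\begin{proof}
By symmetry, suppose that $\alpha$ preserves $\Q v_i$. By \eqref{eq:transv}, we have $\alpha=t(v_i,cv_j^*)$ with $c\neq0$. Choose $k\neq i,j$ and a nontrivial element $\beta\in\Lambda\cap G_{ik}(\bv)$.

If $\beta$ preserves $\Q v_i$, then $\beta=t(v_i,c'v_k^*)$ with $c'\neq0$, and $\{\alpha,\beta\}$ is a pencil. Otherwise $v_i$ and $\beta v_i$ are independent. Since $v_j^*\circ\beta=v_j^*$, we have $\beta\alpha\beta^{-1}=t(\beta v_i,cv_j^*)$, which forms a pencil with $\alpha$. Both cases contradict the hypothesis.
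\end{proof}

\begin{proposition}\label{prop:adjacent}
Let $n\geq4$ and suppose that $\Lambda\leq\Gamma$ contains no pencil. If $\bv$ is $\Lambda$-rich, then neither basis on the right side of \eqref{eq:three} is $\Lambda$-rich.
\end{proposition}
\begin{proof}
Reversing the order of $v_1,\dots,v_4$ exchanges the two bases, up to order. So it suffices to treat
\[\bv'=(v_1,v_2,v_2+v_3,v_4,\dots,v_n)=u\bv,\qquad\text{where }u=t(v_2,v_3^*).\]
Suppose that $\bv'$ is $\Lambda$-rich. Choose nontrivial elements $\alpha\in\Lambda\cap G_{12}(\bv)$ and $\beta'\in\Lambda\cap G_{34}(\bv')$. Write $\beta'=u\beta u^{-1}$ with $\beta\in G_{34}(\bv)$.

All these elements fix $v_5,\dots,v_n$ and preserve $A\oplus B$, where $A=\langle v_1,v_2\rangle$ and $B=\langle v_3,v_4\rangle$. Put $a=\alpha|_A$ and $b=\beta|_B$, and define $x\colon B\to A$ by $x(z)=v_3^*(z)v_2$. In block form on $A\oplus B$,
\[\alpha=\begin{pmatrix}a&0\\0&1\end{pmatrix},\qquad
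u=\begin{pmatrix}1&x\\0&1\end{pmatrix},\qquad
\beta'=\begin{pmatrix}1&x(b-1)\\0&b\end{pmatrix}.\]
Therefore $\Lambda$ contains
\[\tau=\beta'^{-1}\alpha\beta'\alpha^{-1}=\begin{pmatrix}1&(a-1)x(b-1)\\0&1\end{pmatrix}.\]
This is the map $z\mapsto z+f(z)w$, where $w=(\alpha-1)v_2\in A$ and $f=v_3^*\circ(\beta-1)$.

Lemma~\ref{lem:moves} for $\bv$ shows that $w\neq0$. The same lemma for $\bv'$ shows that $\beta'$ does not preserve $\Q v_4$. As $u$ fixes $v_4$, neither does $\beta$, and so $f(v_4)=v_3^*(\beta v_4)\neq0$. The form $f$ vanishes on $A$. Hence $\tau=t(w,f)$ is a transvection, and $f\circ\alpha=f$.

It follows that $\alpha\tau\alpha^{-1}=t(\alpha w,f)$. This element does not form a pencil with $\tau$, so $\alpha$ preserves $\Q w$. By \eqref{eq:transv}, we get $\alpha=t(w,g)$ with $g\neq0$ and $g(v_4)=0$. Then $f$ and $g$ are independent, so $\{\tau,\alpha\}$ is a pencil. This is a contradiction.
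\end{proof}

\subsection{The proofs of Theorems \ref{thC} and \ref{thA}}

\begin{proof}[Proof of Theorem \ref{thC}]
The coinvariants are generated by the elements $[\bv]\otimes F$. Fix one, and let $Z$ be the set of $y\in Y$ for which $\bv$ is $\Lambda_y$-rich. Write $F=F_1+F_2$ with $F_1\in\M_Z$ and $F_2\in\M_{Y\setminus Z}$. By Lemma~\ref{lem:kill}, the class of $[\bv]\otimes F_2$ vanishes.

Let $\bv'$ and $\bv''$ be the two bases on the right side of \eqref{eq:three}. No $\Lambda_y$ contains a pencil. So by Proposition~\ref{prop:adjacent}, neither $\bv'$ nor $\bv''$ is $\Lambda_y$-rich for any $y\in Z$. Lemma~\ref{lem:kill} now shows that both terms on the right of
\[[\bv]\otimes F_1=[\bv']\otimes F_1+[\bv'']\otimes F_1\]
vanish in the coinvariants.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thA}]
If $\Lambda$ has finite index, apply Theorem~\ref{thm:BS}. Otherwise, Proposition~\ref{prop:pencil} shows that $\Lambda\cap\Gamma$ contains no pencil. By Theorem~\ref{thC} and \eqref{eq:duality}, its cohomology in degree $\binom n2$ vanishes for all coefficient modules. Hence $\vcd\Lambda<\binom n2$.
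\end{proof}

Theorem~\ref{thA} also constrains reducible subgroups of full dimension.

\begin{corollary}
Let $\Lambda\leq\SL_n(\Z)$ satisfy $\vcd\Lambda=\binom n2$. Then a finite-index subgroup $\Lambda'\leq\Lambda\cap\Gamma$ preserves a flag $0=W_0\subsetneq\dots\subsetneq W_r=V$ with the following properties.
\begin{enumerate}
\item[(a)] Let $U$ be the group of integral matrices that preserve the flag and act trivially on all its quotients. Then $\Lambda'\cap U$ has finite index in $U$.
\item[(b)] If $\dim W_i/W_{i-1}\geq4$, then the image $\Lambda_i$ of $\Lambda'$ in $\SL(W_i/W_{i-1})$ is an arithmetic subgroup.
\end{enumerate}
\end{corollary}
\begin{proof}
Choose $\Lambda'$ and the flag so that $r$ is as large as possible. Each $\Lambda_i$ is then strongly irreducible. With $n_i=\dim W_i/W_{i-1}$, we have
\[\binom n2=\cd\Lambda'\leq\cd(\Lambda'\cap U)+\sum_i\cd\Lambda_i\leq\cd U+\sum_i\binom{n_i}2=\binom n2.\]
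Thus $\Lambda'\cap U$ and $U$ have the same Hirsch length, which gives (a). Also $\cd\Lambda_i=\binom{n_i}2$ for all $i$, so Theorem~\ref{thA} gives (b).
\end{proof}

\begin{remark}\label{rem:three}
Lemma~\ref{lem:kill} holds for $n=3$. Together with \eqref{eq:duality}, it shows that if $\Lambda\leq\Gamma$ has cohomological dimension $3$, then $\Q^3$ has a $\Lambda$-rich basis. The proof of Proposition~\ref{prop:adjacent} needs two disjoint pairs of basis vectors, and we have no substitute for it when $n=3$.
\end{remark}

\section{Products of groups of rank four}\label{sec:four}

Theorem~\ref{thC} says that a subgroup of $\SL_4(\Z)$ without pencils loses at least one dimension. We now show that, in a direct product, one dimension is lost for every factor.

\begin{lemma}\label{lem:comm}
Let $n=4$. Let $\Delta,\Delta'\leq\Gamma$ normalize each other, and suppose that $\cd\Delta+\cd\Delta'\geq11$. Then $[\Delta,\Delta']$ contains a pencil.
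\end{lemma}
\begin{proof}
One of the two groups has dimension $6$, and hence so does $E=\Delta\Delta'$.

\smallskip\noindent\textbf{Case 1.} \emph{The group $E$ is strongly irreducible.} By Theorem~\ref{thA}, it has finite index in $\SL_4(\Z)$. Every infinite normal subgroup of such a group has finite index, by the normal subgroup theorem \cite[Chapter IV]{Margulis}. So for some $N\geq1$, both $\Delta$ and $\Delta'$ contain all $e_{ij}^N$. Then $[\Delta,\Delta']$ contains the pencil $\{e_{13}^{N^2},e_{14}^{N^2}\}$.

\smallskip\noindent\textbf{Case 2.} \emph{The group $E$ is not strongly irreducible.} After passing to finite-index subgroups, $\Delta$ and $\Delta'$ preserve a common subspace $0\neq W\neq V$. Identify $U=\Hom(V/W,W)$ with the group of automorphisms of $V$ that act trivially on $W$ and on $V/W$. Put $u=\dim U$. Let $\overline\Delta$ and $\overline\Delta{}'$ be the images of our two groups in $\Gamma(W)\times\Gamma(V/W)$, a group of cohomological dimension $6-u$. We have
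\[11\leq\rk(\Delta\cap U)+\cd\overline\Delta+\rk(\Delta'\cap U)+\cd\overline\Delta{}'.\]
The four terms are at most $u$, $6-u$, $u$ and $6-u$, so at most one of these bounds is strict. After exchanging $\Delta$ and $\Delta'$ if necessary, $\Delta\cap U$ spans $U$ and $\cd\overline\Delta{}'=6-u$.

The group $\overline\Delta{}'$ acts linearly on $U$ by conjugation. Let
\[U'=\sum_{\gamma\in\overline\Delta{}'}(\gamma-1)U.\]
Taking commutators of $\Delta'$ with $\Delta\cap U$, we see that every element of $U'$ has a positive integer multiple in $[\Delta,\Delta']$. It therefore suffices to find a pencil in $U'$.

Suppose that $\dim W=2$. Then $\cd\overline\Delta{}'=2$ while $\cd\Gamma(V/W)=1$, so $\overline\Delta{}'$ contains an element $(\alpha,1)$ with $\alpha\neq1$. Choose $0\neq w\in(\alpha-1)W$. Then $U'$ contains the plane $\Hom(V/W,\Q w)$, and hence a pencil.

Suppose that $\dim W$ is $1$ or $3$. Then any two independent elements of $U$ form a pencil, so we need only show that $\dim U'\geq2$. The group $\overline\Delta{}'$ acts faithfully on $U\cong\Q^3$, with determinant $1$ and preserving a lattice. It acts trivially on $U/U'$. If $\dim U'\leq1$, then it also acts trivially on $U'$, so it is free abelian of rank at most $2$. This contradicts $\cd\overline\Delta{}'=3$.
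\end{proof}

The use of commutators in the next proof is a standard device for subgroups of direct products; compare \cite{BHMS}.

\begin{proposition}\label{prop:products}
Let $\Gamma_1,\dots,\Gamma_h$ be copies of the level $3$ subgroup of $\SL_4(\Z)$, and let $\Delta\leq\Gamma_1\times\dots\times\Gamma_h$. If no $\Delta\cap\Gamma_i$ contains a pencil, then $\cd\Delta\leq5h$.
\end{proposition}
\begin{proof}
Let $\Delta_i$ and $\Delta_i'$ be the projections to $\Gamma_i$ of
\[\Delta\cap(\Gamma_1\times\dots\times\Gamma_i)\qquad\text{and}\qquad\Delta\cap(\Gamma_i\times\dots\times\Gamma_h),\]
respectively. Both are normal in the projection of $\Delta$, so they normalize each other. The commutator of an element of the first displayed group with an element of the second has all coordinates trivial except possibly the $i$th. Hence $[\Delta_i,\Delta_i']\subseteq\Delta\cap\Gamma_i$, and Lemma~\ref{lem:comm} gives $\cd\Delta_i+\cd\Delta_i'\leq10$.

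The groups $\Delta_i$ are the successive quotients of a normal series of $\Delta$, and so are the groups $\Delta_i'$. Therefore
\[2\cd\Delta\leq\sum_{i=1}^h(\cd\Delta_i+\cd\Delta_i')\leq10h.\qedhere\]
\end{proof}

\section{Koszul argument}\label{sec:koszul}

\subsection{Cubes of Steinberg modules}

For $I\subseteq\{1,\dots,n-1\}$, let $0=p_0<\dots<p_r=n$ be the elements of $\{0,\dots,n\}\setminus I$, and set
\[Q_I=\bigoplus_{\substack{V=V_1\oplus\dots\oplus V_r\\ \dim V_t=p_t-p_{t-1}}}\St(V_1)\otimes\dots\otimes\St(V_r).\]
For $j\notin I$, the product \eqref{eq:product} of two adjacent factors defines a $\GL(V)$-map $Q_I\to Q_{I\cup\{j\}}$. By associativity, these maps form a commutative cube.

\begin{definition}
For disjoint subsets $I,S\subseteq\{1,\dots,n-1\}$, let $C(I,S)$ be the cochain complex with
\[C^q(I,S)=\bigoplus_{T\subseteq S,\ |T|=q}Q_{I\cup T},\]
whose differential is the alternating sum of the maps of the cube. Put $K(I,S)=\HH^0(C(I,S))$.
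\end{definition}

Each $K(I,S)$ is a subgroup of $Q_I$, so it is free abelian. We have $K(\{1,\dots,n-1\},\emptyset)=\St(V)$. Up to reindexing, $C(\emptyset,\{1,\dots,n-1\})$ is the reduced bar complex for the product \eqref{eq:product}. The Koszul property of Steinberg modules is the following statement.

\begin{theorem}[Miller--Nagpal--Patzt \cite{MNP}; see also \cite{MPW}]\label{thm:MNP}
For every $n\geq1$, the complex $C(\emptyset,\{1,\dots,n-1\})$ has no cohomology in positive degrees.
\end{theorem}

The next lemma is a form of the distributivity property of Koszul algebras \cite[Chapters 1--2]{PP}. We include the proof because we need it over $\Z$.

\begin{lemma}\label{lem:cube}
Let $I,S\subseteq\{1,\dots,n-1\}$ be disjoint, and let $j\in\{1,\dots,n-1\}\setminus(I\cup S)$.
\begin{enumerate}
\item[(a)] There is a $\GL(V)$-equivariant isomorphism
\[K(I,S)\cong\bigoplus_{\substack{V=V'\oplus V''\\ \dim V'=j}}K(I',S')\otimes K(I'',S'').\]
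Here the first factor is formed for $V'$ from the elements of $I$ and $S$ below $j$. The second is formed for $V''$ from the elements above $j$, shifted down by $j$.
\item[(b)] There is a short exact sequence of $\GL(V)$-modules
\[0\longrightarrow K(I,S\cup\{j\})\longrightarrow K(I,S)\longrightarrow K(I\cup\{j\},S)\longrightarrow0.\]
\end{enumerate}
\end{lemma}
\begin{proof}
The differential of $C(I,S)$ never multiplies across position $j$. So $C(I,S)$ is the direct sum of the complexes $C(I',S')\otimes C(I'',S'')$. All terms are free abelian, and taking $\HH^0$ gives (a).

We claim that $\HH^q(C(I,S))=0$ for all disjoint $I,S$ and all $q>0$. We use induction on $|I|$. If $I=\emptyset$, then repeating the decomposition above writes $C(I,S)$ as a sum of tensor products of the complexes in Theorem~\ref{thm:MNP}. Each of these has free cohomology concentrated in degree $0$, so the K\"unneth formula proves the claim.

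For the inductive step, the summands of $C(I,S\cup\{j\})$ with $j\in T$ form a subcomplex. This gives a short exact sequence
\[0\longrightarrow C(I\cup\{j\},S)[-1]\longrightarrow C(I,S\cup\{j\})\longrightarrow C(I,S)\longrightarrow0.\]
By induction, the last two complexes have cohomology only in degree $0$. The long exact sequence proves the claim for $(I\cup\{j\},S)$, and its first terms give (b).
\end{proof}

\subsection{The proofs of Theorems \ref{thD} and \ref{thB}}

\begin{proof}[Proof of Theorem \ref{thD}]
Suppose that $\HH_k(\Gamma;\St(V)\otimes\M)\neq0$. Since $\lceil(n-3)/5\rceil=\lfloor(n+1)/5\rfloor$, it suffices to show that $k\geq(n-3)/5$.

Call a pair $(I,S)$ \emph{live} if
\[\HH_{k-|S|}(\Gamma;K(I,S)\otimes\M)\neq0.\]
The pair $(\{1,\dots,n-1\},\emptyset)$ is live. The sequence in Lemma~\ref{lem:cube}(b) consists of free abelian groups, so it remains exact after tensoring with $\M$. Its long exact homology sequence shows the following. If $(I,S)$ is live and $j\in I$, then at least one of
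\[(I\setminus\{j\},S)\qquad\text{and}\qquad(I\setminus\{j\},S\cup\{j\})\]
is live. If the first is live, we pass to it and say that we \emph{cut} at $j$. Otherwise we pass to the second and say that we \emph{mark} $j$.

\smallskip\noindent\textbf{Step 1: choosing the cuts.} Start with $(\{1,\dots,n-1\},\emptyset)$ and apply this operation at $j=4$. After a cut at $j$, apply it next at $j+4$. After a mark at $j$, apply it next at $j+1$. Stop when the next position is at least $n$. Let $(I,S)$ be the resulting live pair.

The cuts divide $[0,n]$ into intervals. The last interval may have length at most $3$. Apart from this, an interval containing $m$ marks has length $4+m$. Let $h$ be the number of intervals of length exactly $4$. An interval of length $4+m$ contributes $\max(1,m)\geq(4+m)/5$ to the sum $h+|S|$. Hence
\begin{equation}\label{eq:count}
h+|S|\geq\frac{n-3}5.
\end{equation}
Since $(I,S)$ is live, $k\geq|S|$. So we may assume that $h\geq1$.

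\smallskip\noindent\textbf{Step 2: passing to a direct product.} Apply Lemma~\ref{lem:cube}(a) at every cut. This writes $K(I,S)$ as a direct sum over the ordered decompositions of $V$ whose dimensions are the lengths of the intervals. The group $\Gamma$ permutes the summands. Each summand has the form
\[\St(A_1)\otimes\dots\otimes\St(A_h)\otimes N,\]
where $A_1,\dots,A_h$ are the parts of dimension $4$, and $N$ is a free abelian group built from the remaining parts. Write $D=\St(A_1)\otimes\dots\otimes\St(A_h)$. By Shapiro's lemma, there is a decomposition whose stabilizer $L\leq\Gamma$ satisfies
\[\HH_{k-|S|}(L;D\otimes N\otimes\M)\neq0.\]

Let $H$ be the normal subgroup of $L$ that acts trivially on the remaining parts. It is an arithmetic subgroup of $\prod_i\SL(A_i)$ contained in $\prod_i\Gamma(A_i)$, and it acts trivially on $N$. By the Hochschild--Serre spectral sequence, there is some $q\leq k-|S|$ with $\HH_q(H;D\otimes\M)\neq0$. Theorem~\ref{thm:BS} then gives
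\[\HH^{6h-q}(H;\M)\neq0.\]

\smallskip\noindent\textbf{Step 3: counting dimensions.} A pencil in $\GL(A_i)$, extended by the identity on the other parts, is a pencil in $\GL(V)$. No $\Lambda_y$ contains a pencil, so Proposition~\ref{prop:products} gives $\cd(H\cap\Lambda_y)\leq5h$ for every $y\in Y$. By Lemma~\ref{lem:coind}, we must have $6h-q\leq5h$. Therefore
\[k\geq q+|S|\geq h+|S|,\]
and \eqref{eq:count} completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thB}]
By Proposition~\ref{prop:pencil}, the group $\Lambda\cap\Gamma$ contains no pencil. Theorem~\ref{thD} and \eqref{eq:duality} show that $\HH^j(\Lambda\cap\Gamma;M)=0$ for every module $M$ and every $j>\binom n2-\lfloor(n+1)/5\rfloor$.
\end{proof}

\end{document}
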